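\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\db}{\bar\partial}
\newcommand{\PSL}{\mathrm{PSL}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Special values for Kleinian groups]{Eisenstein cohomology for Kleinian groups and the special values of Apollonian Dirichlet series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any geometrically finite Kleinian group with cusps, we prove a rationality theorem for critical values of the Dirichlet series in the constant terms of its Eisenstein series. For a lattice, arithmetic or not, the absolutely convergent critical values are algebraic multiples of $1/\pi$. For the Apollonian gasket they are governed by periods of cusp forms of level one. For example, a sum over the points of tangency of the strip packing equals $5/(2\pi)$.
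\end{abstract}

\maketitle

Let $\mathcal O$ be an imaginary quadratic ring of integers of class number one, and suppose that $\psi((c))=(\bar c/c)^n$ is a well-defined Hecke character. The constant term of the corresponding Eisenstein series for $\PSL_2(\mathcal O)$ contains the Dirichlet series $L(s-1,\psi)/L(s,\psi)$. Damerell's theorem \cite{Da} expresses both $L$-values through the same elliptic period when $s=t$ is an integer with $2\le t\le n$. The period cancels, so that
$$
\pi\, L(t-1,\psi)/L(t,\psi)\ \in\ \overline\Q .
$$
Harder \cite{Ha} explained this fact by the rational structure on the cohomology of congruence subgroups.

The Dirichlet series in question exists for every Kleinian group with a cusp, but in general there is no Euler product and there are no Hecke operators. The problem considered here is to determine its special values for such groups: for non-arithmetic and non-congruence lattices, and for thin groups such as the symmetry group of the Apollonian gasket. It is a concrete instance of the question of how much of the theory of automorphic forms extends to thin groups (see \cite[\S1]{Wh}).

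\medskip

Let $\Gamma\subset\PSL_2(\C)$ be a non-elementary geometrically finite group with cusps. For each class $\fa$ of cusps, choose $\sigma_\fa\in\PSL_2(\C)$ taking $\infty$ to a representative. Let $\Lambda_\fa\subset\C$ be the group of translations in $\sigma_\fa^{-1}\Gamma\sigma_\fa$. If its rank is one, we arrange that $\Lambda_\fa=\Z$. Writing $(c,d)$ for the bottom row of $g$, put
$$
Z_{\fa\fb}(n,s)\ =\sum_{\substack{g\in\Lambda_\fa\backslash\sigma_\fa^{-1}\Gamma\sigma_\fb/\Lambda_\fb\\ c\neq0}}\Big(\frac{\bar c}{c}\Big)^{n}|c|^{-2s}.
$$
We call the integers $t$ with $2\le t\le n$ \emph{critical}. Let $E\subset\C$ be a field, stable under complex conjugation, that contains $i$ and the entries of the $\sigma_\fa$ and of the elements of $\Gamma$. A \emph{period field} is an extension of $E$ over which the periods of Eichler integrals on the conformal boundary are defined; see Def.\,\ref{def:period}.

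\begin{theorem}\label{thm:main}
Let $t$ be critical, and assume $t\ge3$ if $\Gamma$ is a lattice. Then $Z_{\fa\fb}(n,t)$ converges absolutely, and:
\begin{enumerate}
\item[(i)] $\pi Z_{\fa\fb}(n,t)$ belongs to every period field for $(n,t)$.
\item[(ii)] If $\Gamma$ is a lattice, then $\pi Z_{\fa\fb}(n,t)\in E$. After conjugating $\Gamma$ and choosing the $\sigma_\fa$ suitably, $E$ may be taken to be a number field.
\end{enumerate}
\end{theorem}

For the Apollonian gasket the periods can be identified. The \emph{strip packing} is the Apollonian packing generated by the lines $\operatorname{Im}z=0$, $\operatorname{Im}z=1$ and the circles of diameter $1$ centred at $i/2$ and $1+i/2$. At a point $p$ where two circles of a packing touch, let $\kappa_p$ be the mean of their curvatures, and $\theta_p$ the angle between their common tangent and the horizontal. For even $n\ge2$ put
$$
A(n,s)\ =\ \sum_{p}\frac{\cos(n\theta_p)}{\kappa_p^{\,s}},
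$$
summed over the points of tangency of the strip packing in the square $[0,1)+i[0,1)$. For a Hecke eigenform $f\in S_{2m}(\mathrm{SL}_2(\Z))$ put $L^*(f,j)=\int_0^\infty f(iy)y^{j-1}dy$. Let $K_{n,t}\subset\R$ be the field generated by the ratios $L^*(f,j)/L^*(f,1)$, where $t\le m\le n$ and $1\le j\le 2m-1$.

\begin{theorem}\label{thm:apollo}
Let $n$ be even and $2\le t\le n$.
\begin{enumerate}
\item[(i)] We have $\pi A(n,t)\in K_{n,t}$.
\item[(ii)] For $n\le4$ the values are
$$
A(2,2)=\frac5{2\pi},\qquad A(4,2)=\frac{15}{4\pi},\qquad A(4,3)=\frac7{2\pi},\qquad A(4,4)=\frac{10}{3\pi}.
$$
If $\Delta$ is Ramanujan's cusp form and $\vartheta=L^*(\Delta,2)/L^*(\Delta,1)$, then
$$
A(6,6)=\frac{65}{21\pi}\left(1-\frac{17875}{691\,(29713+47250\,\vartheta)}\right).
$$
\item[(iii)] If $n\le4$, then in every bounded Apollonian packing the sum of $e^{in\theta_p}\kappa_p^{-t}$ over the points of tangency off the outer circle is $0$.
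\end{enumerate}
\end{theorem}

The proof attaches two numbers $\alpha_\fa,\beta_\fa$ to each cusp and each cohomology class of $\Gamma$ that is represented by Eichler integrals on the conformal boundary. Poincar\'e duality shows that the vectors $(\alpha,\beta)$ span an isotropic space. Eisenstein series supply enough classes to force $\beta$ to be a linear function of $\alpha$, with matrix essentially $\pi Z(n,t)$. The space is defined over any period field, and hence so is the matrix.

This use of duality is due to Harder. It is carried out for $\mathrm{GL}_N$ in \cite[Ch.\,6]{HR} and for orthogonal groups in \cite{BR}, where Hecke operators isolate the relevant part of the boundary. In their place we use the fact that the cup product of two such classes vanishes pointwise on the conformal boundary.

For $n=t$ the coefficients are holomorphic, and the Eichler integrals with poles that we need go back to Ahlfors \cite{Ah} and Bers \cite{Be}, and, for poles at cusps, to Sullivan \cite{Su} and Kra \cite{Kr1}. Kra \cite{Kr2} evaluated related series at cusps of rank two, and Kapovich \cite{Ka} applied Eisenstein series to Dehn surgery. We do not claim that the case $n=t$ with all cusps of rank two is new. For Apollonian packings, sums over the circles touching one fixed circle reduce to Epstein zeta functions \cite{Ko}, and generating series of curvatures are related to theta functions in \cite{Wh}. We know of no earlier evaluation of any of the sums in Thm.\,\ref{thm:apollo}.

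\tableofcontents

\section{Preliminaries on Kleinian groups}

\subsection{Cusps}\label{sec:cusps}
Let $\Omega$ be the domain of discontinuity of $\Gamma$. It is empty exactly when $\Gamma$ is a lattice. Conjugating by one of the $\sigma_\fa$, we may assume $\Omega\subset\C$. We write $z=x+iy$ and $Y=z-\bar z$.

Let $\Gamma_\fa$ be the stabilizer of $\infty$ in $\sigma_\fa^{-1}\Gamma\sigma_\fa$, and put $e_\fa=[\Gamma_\fa:\Lambda_\fa]$. Choose a $\Gamma_\fa$-invariant affine subspace $\Pi_\fa\subset\C$ parallel to $\R\Lambda_\fa$. Let $U_\fa$ be the set of points of the closed upper half-space at Euclidean distance greater than $\rho$ from $\Pi_\fa$.

We use geometric finiteness in the following standard form \cite{Mar,Bo}. For large $\rho$, the regions $\gamma\sigma_\fa U_\fa$ at distinct parabolic points form a locally finite family with disjoint closures in $\HH^3\cup\Omega$. Their complement $X$ is a manifold with corners on which $\Gamma$ acts properly and cocompactly. In particular $\Gamma$ is finitely generated, and it has finitely many orbits on the components of $\Omega$.

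\subsection{Convergence}
Fix $(n,t)$ as in Thm.\,\ref{thm:main}, and put $N(g)=|c|^2+|d|^2$. For fixed $h$ we have $N(gh)\asymp N(g)$.

\begin{lemma}\label{lem:conv}
The sum of $N(g)^{-t}$ over $\Lambda_\fa\backslash\sigma_\fa^{-1}\Gamma$ is finite, and $Z_{\fa\fb}(n,t)$ converges absolutely.
\end{lemma}

\begin{proof}
Take a small ball $B$ in the interior of $X$ whose translates are disjoint. For $g\in\sigma_\fa^{-1}\Gamma$, the set $gB$ has Euclidean volume $\gg N(g)^{-3}$ and lies within $\rho$ of $\Pi_\fa$. That region has finite volume modulo $\Lambda_\fa$, which settles $t\ge3$. If $\Omega\ne\emptyset$, the same argument with the area of a disc in $X\cap\Omega$ settles $t=2$.

For $g\in\sigma_\fa^{-1}\Gamma\sigma_\fb$ with $c\ne0$, the \emph{pole} $p=-d/c$ is a limit point of $\sigma_\fb^{-1}\Gamma\sigma_\fb$. It therefore lies within $\rho$ of $\Pi_\fb$. So the double cosets have representatives with $p$ bounded, and for these $|c|^2\asymp N(g)$.
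\end{proof}

\subsection{The coefficient module}
Put
$$
k=n+t-2,\qquad l=n-t,\qquad w(c)=\bar c^{\,l}c^{-k-2}=(\bar c/c)^n|c|^{-2t}.
$$
Then $k-l=2t-2$ is even and positive. The action of weight $(u,v)$ sends $\varphi$ to $(cz+d)^{-u}\overline{(cz+d)}^{\,-v}\varphi(gz)$. We write $\varphi|g$ for the action of weight $(-k,-l)$. By Bol's identity, $\partial^{k+1}$ and $\db^{l+1}$ intertwine it with the actions of weights $(k+2,-l)$ and $(-k,l+2)$.

Let $V$ be the space of polynomials of degree at most $k$ in $z$ and at most $l$ in $\bar z$. On a connected open set, $V$ is the common kernel of these two operators, also among distributions. It carries the invariant symmetric form
$$
\langle P,P'\rangle=\sum_{u\le k,\ v\le l}(-1)^{u+v}\,\partial^u\db^vP\cdot\partial^{k-u}\db^{l-v}P' .
$$
A cocycle is a map $r:\Gamma\to V$ with $r_{\gamma\delta}=r_\gamma|\delta+r_\delta$.

Suppose a group acts properly on a manifold, $r$ is a cocycle for it, and $\chi$ is a smooth function with $\sum_\gamma\chi\circ\gamma=1$, the sum being locally finite. The averaging operator
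\begin{equation}\label{eq:average}
\varphi\ \longmapsto\ \sum_\gamma(\chi\circ\gamma)\,(\varphi|\gamma-r_\gamma)
\end{equation}
produces a solution of $\varphi|\gamma-\varphi=r_\gamma$. It leaves $\varphi$ unchanged on any invariant set where $\varphi$ was already a solution. This also applies to $V$-valued maps $\Psi$, with $(\Psi|\gamma)(q)=\Psi(\gamma q)|\gamma$.

\section{Eichler integrals and the cohomology of the boundary}

\subsection{Periods}
Call a smooth $1$-periodic function on a half-plane $\pm y\gg0$ \emph{negligible} if it decays exponentially together with all its derivatives.

\begin{definition}\label{def:period}
An \emph{Eichler integral} on a component $D$ of $\Omega$ is a smooth function $\varphi$ on $D$ with $\db^{l+1}\varphi=0$ and the following properties.
\begin{enumerate}
\item[(a)] For every $\gamma\in\Gamma$ stabilizing $D$, we have $\varphi|\gamma-\varphi\in V$.
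\item[(b)] Suppose $\fa$ has rank one and $\tau\in\Gamma\sigma_\fa$ maps one of the half-planes $\pm y\gg0$ into $D$. Then on that half-plane, $\varphi|\tau$ is a polynomial in $V\oplus\C z^{k+1}$ plus a negligible function.
\end{enumerate}
The polynomials in (a) and (b) are the \emph{periods} of $\varphi$. A field $K$ with $E\subset K\subset\C$ is a \emph{period field} if, on each $D$, the Eichler integrals are spanned by those whose periods have coefficients in $K$.
\end{definition}

A \emph{system} is a pair $(r,\varphi)$, where $r$ is a cocycle and $\varphi$ is a function on $\Omega$ that is an Eichler integral on each component and satisfies $\varphi|\gamma-\varphi=r_\gamma$ for all $\gamma\in\Gamma$. For a lattice, a system is just a cocycle.

For $\delta\in\Gamma_\fa$ put $r^\fa_\delta=r_{\sigma_\fa\delta\sigma_\fa^{-1}}|\sigma_\fa$. By \eqref{eq:average} there is a smooth function $\Phi_\fa$ on $\C$ with $\Phi_\fa|\delta-\Phi_\fa=r^\fa_\delta$ for all $\delta\in\Gamma_\fa$. In rank one we choose it equal to $\varphi|\sigma_\fa$ near the closure of $U_\fa\cap\C$. The functions $\partial^{k+1}\Phi_\fa$ and $\db^{l+1}\Phi_\fa$ are $\Lambda_\fa$-periodic.

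\subsection{Two invariants at each cusp}\label{sec:invariants}
Fix a system and a cusp $\fa$, and drop the subscript.

\subsubsection{Rank two}
Dividing Fourier coefficients, we find a smooth periodic $\Phi_0$ such that $\partial^{k+1}(\Phi-\Phi_0)$ is constant. Then $\db^{l+1}(\Phi-\Phi_0)$ is periodic and killed by $\partial^{k+1}$, so it is constant too. Hence $P=\Phi-\Phi_0$ is a polynomial, and
$$
P\in\alpha z^{k+1}+\frac{\beta\,\bar z^{\,l+1}}{(l+1)\operatorname{area}(\C/\Lambda)}+V,\qquad r^\fa_\lambda=P(z+\lambda)-P(z)\quad(\lambda\in\Lambda).
$$
The cocycle determines $P$ up to a constant, so $\alpha$ and $\beta$ are well defined.

\subsubsection{Rank one}
Let $P^\pm$ be the periods of $\varphi|\sigma_\fa$ on the half-planes $\pm y\gg0$. Both satisfy $P(z+1)-P(z)=r^\fa_1$. So $P^+-P^-$ is a polynomial in $y$, and its degree is at most $l$. Let $\alpha$ be the common coefficient of $z^{k+1}$ in $P^\pm$, and put
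$$
\beta=\tfrac i2\cdot\big(\text{the coefficient of }\bar z^{\,l}\text{ in }P^+-P^-\big).
$$

In either rank, if $r$ and the periods of $\varphi$ have coefficients in a field $K\supset E$, then $\alpha,\beta\in K$. In rank two this holds because $P$ solves linear equations over $K$ and the area lies in $E$.

\begin{lemma}\label{lem:local}
For two systems, the second marked by primes,
$$
\int_{\C/\Lambda}\big(\partial^{k+1}\Phi\;\db^{l+1}\Phi'-\db^{l+1}\Phi\;\partial^{k+1}\Phi'\big)\,dx\,dy=(k+1)!\,l!\,(\alpha\beta'-\beta\alpha').
$$
\end{lemma}

\begin{proof}
Since $k\equiv l\pmod 2$, integration by parts shows that the integral is unchanged when we add to $\Phi$ or $\Phi'$ a smooth periodic function, negligible at both ends in rank one. In rank two we may therefore replace $\Phi$ and $\Phi'$ by $P$ and $P'$, and the formula follows.

In rank one we replace $\Phi$ by $P^-+q(y)$, where $q$ is smooth, is $0$ for $y\ll0$, and is $P^+-P^-$ for $y\gg0$. We treat $\Phi'$ likewise. Now
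$$
\partial^{k+1}\Phi=(k+1)!\,\alpha+(-i/2)^{k+1}q^{(k+1)},\qquad \db^{l+1}\Phi=(i/2)^{l+1}q^{(l+1)}.
$$
The second function has compact support in $y$, and its integral is $l!\,\beta$. The terms involving both $q$ and its primed counterpart cancel after $k-l$ integrations by parts.
\end{proof}

\section{Poincar\'e duality}

\begin{proposition}\label{prop:duality}
For any two systems, $\ \sum_\fa e_\fa^{-1}(\alpha_\fa\beta'_\fa-\beta_\fa\alpha'_\fa)=0$.
\end{proposition}

\begin{proof}
For a smooth function $\varphi$, let $J\varphi(z)\in V$ be the following polynomial in a variable $\zeta$:
$$
J\varphi(z)=\sum_{u\le k,\ v\le l}\frac{\partial^u\db^v\varphi(z)}{u!\,v!}(\zeta-z)^u(\bar\zeta-\bar z)^v .
$$
It is the unique element of $V$ congruent to the Taylor series of $\varphi$ at $z$ modulo the ideal generated by $(\zeta-z)^{k+1}$ and $(\bar\zeta-\bar z)^{l+1}$. Holomorphic changes of coordinate respect these ideals. Thus $J(\varphi|g)(z)=J\varphi(gz)|g$, and $JP(z)=P$ for $P\in V$.

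The derivatives of $J\varphi$ telescope:
\begin{align*}
\partial_zJ\varphi&=\sum_{v\le l}\frac{\partial^{k+1}\db^v\varphi}{k!\,v!}(\zeta-z)^k(\bar\zeta-\bar z)^v,\\
\partial_{\bar z}J\varphi&=\sum_{u\le k}\frac{\partial^u\db^{l+1}\varphi}{u!\,l!}(\zeta-z)^u(\bar\zeta-\bar z)^l .
\end{align*}
When we pair these, only $u=v=0$ contributes. Hence
\begin{equation}\label{eq:cup}
\langle dJ\varphi\wedge dJ\varphi'\rangle=(-1)^k\big(\partial^{k+1}\varphi\;\db^{l+1}\varphi'-\db^{l+1}\varphi\;\partial^{k+1}\varphi'\big)\,dz\wedge d\bar z .
\end{equation}

Given a system, we define $\Psi:\partial X\to V$ with $\Psi|\gamma-\Psi=r_\gamma$. On $X\cap\Omega$ put $\Psi=J\varphi$. At the point $\sigma_\fa q$, where $q\in\partial U_\fa$ lies vertically above $z$, put $\Psi=J\Phi_\fa(z)|\sigma_\fa^{-1}$. Extend to the translates of these faces by equivariance. Near a corner, both definitions are restrictions of the second formula. So $\Psi$ extends smoothly to $X$, and by \eqref{eq:average} it does so equivariantly.

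For two systems, $\omega=\langle d\Psi\wedge d\Psi'\rangle$ is a closed $\Gamma$-invariant $2$-form on $X$. As $\Gamma\backslash X$ is compact, Stokes's theorem gives $\int_{\Gamma\backslash\partial X}\omega=0$.

By \eqref{eq:cup}, $\omega$ vanishes on $X\cap\Omega$, because $\db^{l+1}\varphi=\db^{l+1}\varphi'=0$ there. Vertical projection identifies the face at $\fa$ with the set of $z$ within $\rho$ of $\Pi_\fa$. The orientation sign is the same for all cusps, and outside this set the integrand of Lem.\,\ref{lem:local} vanishes. By that lemma, the face at $\fa$ contributes a fixed nonzero multiple of $e_\fa^{-1}(\alpha_\fa\beta_\fa'-\beta_\fa\alpha_\fa')$.
\end{proof}

\section{Eisenstein cohomology}

\subsection{The kernel}
For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put
$$
\Theta_g=z^{k+1}|g=(az+b)^{k+1}\,\overline{(cz+d)}^{\,l}/(cz+d).
$$
Modulo $V$, this function is unchanged when $g$ is multiplied on the left by a translation. With $p=-d/c$ we have, modulo $V$,
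\begin{equation}\label{eq:polar}
\Theta_g\equiv(-1)^{k+1}w(c)\,\frac{(\bar z-\bar p)^l}{z-p}\quad(c\ne0),\qquad \Theta_g\equiv w(d)\,z^{k+1}\quad(c=0).
\end{equation}

Write $g$ as a translation times $\operatorname{diag}(N(g)^{-1/2},N(g)^{1/2})\,u$ with $u\in\mathrm{SU}(2)$, and put $\Theta^*_g=N(g)^{-t}\Theta_u$. Then $\Theta^*_g\equiv\Theta_g$ modulo $V$. The functions $\Theta_u$ are uniformly bounded in $L^1$ on each compact set. For fixed $h$, the difference $\Theta_g^*|h-\Theta^*_{gh}$ lies in $V$, and it is $O(N(g)^{-t})$ by compactness of $\mathrm{SU}(2)$.

\subsection{Eisenstein systems}
The map $g\mapsto w(d)$ is a character of $\Gamma_\fa/\Lambda_\fa$. We call $\fa$ \emph{regular} if it is trivial. If $\fa$ is not regular, multiplying the double cosets by $\Gamma_\fa$ shows that $Z_{\fa\fb}(n,t)=Z_{\fb\fa}(n,t)=0$. For regular $\fa$ define
$$
F_\fa=\frac1{e_\fa}\sum_{g\in\Lambda_\fa\backslash\sigma_\fa^{-1}\Gamma}\Theta_g^* .
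$$
By Lem.\,\ref{lem:conv}, this converges in $L^1_{\rm loc}(\C)$. It also converges locally uniformly on $\Omega$, since the poles are limit points. Modulo $V$, the function $F_\fa|h$ is the same sum taken over $\Lambda_\fa\backslash\sigma_\fa^{-1}\Gamma h$. In particular $r_\gamma=F_\fa|\gamma-F_\fa$ is a cocycle.

\begin{proposition}\label{prop:eis}
The pair $(r,F_\fa)$ is a system, with invariants
$$
\alpha_\fb=\delta_{\fa\fb},\qquad \beta_\fb=(-1)^{k+1}\pi Z_{\fa\fb}(n,t)/e_\fa .
$$
If $\fb$ has rank one, then, summing over the double cosets that define $Z_{\fa\fb}$,
\begin{equation}\label{eq:cot}
F_\fa|\sigma_\fb\equiv\delta_{\fa\fb}z^{k+1}-\frac1{e_\fa}\sum w(c)\,(Y-Y(p))^l\,\pi\cot\pi(z-p)\pmod V .
\end{equation}
\end{proposition}

\begin{proof}
Put $F=F_\fa|\sigma_\fb$, and let $Q$ be the distribution $\partial^{k+1}(\bar z^l/z)$. Recall that $\db^{l+1}(\bar z^l/z)=\pi\,l!\,\delta_0$. Termwise differentiation and \eqref{eq:polar} give
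\begin{equation}\label{eq:deriv}
\begin{split}
\db^{l+1}F&=(-1)^{k+1}\frac{\pi\,l!}{e_\fa}\sum w(c)\sum_{\lambda\in\Lambda_\fb}\delta_{p+\lambda},\\
\partial^{k+1}F&=(k+1)!\,\delta_{\fa\fb}+\frac{(-1)^{k+1}}{e_\fa}\sum w(c)\sum_{\lambda\in\Lambda_\fb}Q(z-p-\lambda).
\end{split}
\end{equation}
The outer sums run over double cosets. The rearrangement is justified by Lem.\,\ref{lem:conv} and the bound $Q=O(|z|^{-2t})$ at infinity. The first formula shows that $\db^{l+1}F_\fa=0$ on $\Omega$.

Suppose $\fb$ has rank two, and let $P$ be as in Sect.\,\ref{sec:invariants}. Then $F-P$ is a periodic distribution, so the two distributions in \eqref{eq:deriv} have the same mean values as the corresponding derivatives of $P$. The periodization of $Q$ has mean zero. Indeed, $Q=\partial Q_1$ with $Q_1=O(|z|^{1-2t})$ at infinity, so the convolution of $Q$ with a test function has integral zero. This gives the stated $\alpha_\fb$ and $\beta_\fb$.

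Suppose $\fb$ has rank one. For $m\in\Z$ we have
$$
Y^l/(z-m)\equiv(-1)^l(\bar z-m)^l/(z-m)\pmod V.
$$
By the partial fraction expansion of the cotangent, the right side of \eqref{eq:cot} also satisfies \eqref{eq:deriv}. This proves \eqref{eq:cot}.

Since $\operatorname{Im}p$ is bounded, \eqref{eq:cot} shows that $F$ is a polynomial in $V\oplus\C z^{k+1}$ plus a negligible function on each half-plane $\pm y\gg0$. It also gives $\alpha_\fb=\delta_{\fa\fb}$ and
$$
P^+-P^-=\frac{2\pi i}{e_\fa}\sum w(c)\,(Y-Y(p))^l ,
$$
from which we read off $\beta_\fb$. Condition (b) of Def.\,\ref{def:period} for $\tau=\gamma\sigma_\fb$ follows because $F_\fa|\tau=F+r_\gamma|\sigma_\fb$.
\end{proof}

Applying Prop.\,\ref{prop:duality} to $F_\fa$ and an arbitrary system gives the following.

\begin{corollary}\label{cor:graph}
For every system and every regular cusp $\fa$,
$$
\beta_\fa=(-1)^{k+1}\pi\sum_\fb e_\fb^{-1}Z_{\fa\fb}(n,t)\,\alpha_\fb .
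$$
\end{corollary}

\section{Proof of the main theorem}

Let $K$ be a period field. Choose representatives $D_1,\dots,D_m$ for the components of $\Omega$ modulo $\Gamma$. A system amounts to a cocycle $r$ together with Eichler integrals $\varphi_j$ on $D_j$ such that $\varphi_j|\gamma-\varphi_j=r_\gamma$ on the stabilizer of $D_j$.

The cocycles have a basis defined over $E$, since $\Gamma$ is finitely generated. The Eichler integrals on each $D_j$ have a basis with periods over $K$. In these bases, the compatibility conditions are linear equations over $K$. So the systems are spanned by those whose cocycle and periods are defined over $K$. By Sect.\,\ref{sec:invariants}, the space of all vectors $(\alpha_\fc{},\beta_\fc{})$ of invariants, indexed by the cusps, is defined over $K$.

We may assume that $\fa$ and $\fb$ are regular. By Prop.\,\ref{prop:eis}, this space contains a vector whose $\alpha$-part is $1$ at $\fb$ and $0$ at the other cusps. It therefore contains such a vector with coordinates in $K$. For that vector, Cor.\,\ref{cor:graph} reads
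$$
(-1)^{k+1}\pi Z_{\fa\fb}(n,t)/e_\fb=\beta_\fa\in K .
$$
This proves (i) of Thm.\,\ref{thm:main}.

If $\Gamma$ is a lattice, then $\Omega$ is empty and $E$ is a period field. A lattice can be conjugated into $\PSL_2$ of a number field \cite[Ch.\,3]{MR}. Its parabolic fixed points are then algebraic, so the $\sigma_\fa$ can be chosen algebraic. This proves (ii). \hfill$\Box$

\section{The Apollonian gasket}

\subsection{The group}\label{sec:group}
The reflections in $x=0$, $x=\frac12$, $y=\frac12$ and $|z|=1$ generate a Coxeter group of symmetries of the strip packing. The last three generate a group of order $24$ permuting the four initial circles, and the first is the reflection in a dual circle (cf.\ \cite{GL}). Let $\Gamma$ be the orientation-preserving subgroup. It is generated by
$$
T(z)=z+1,\qquad S(z)=-1/z,\qquad R(z)=i-z .
$$

The Coxeter polyhedron is finite-sided and has a single cusp, at $\infty$. It meets $\C$ in a modular triangle in the half-plane $D=\{y<0\}$. Thus $\Gamma$ is geometrically finite, $\Omega=\Gamma D$ is the union of the open discs of the packing, and the stabilizer of $D$ is $\PSL_2(\Z)$. The points of tangency form the orbit of $\infty$. We take $\sigma=1$ and $E=\Q(i)$, so that $\Lambda=\Z$ and $e=2$.

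For any $g$ with $c\neq0$ we have $g(z)=a/c-c^{-2}(z-p)^{-1}$. The preimages of the lines $y=0$ and $y=1$ therefore touch at $p$ in the direction $c^{-2}$, and their curvatures add up to $2|c|^2$. As $n$ is even,
\begin{equation}\label{eq:geom}
w(c)=e^{in\theta_p}\kappa_p^{-t}=:w_p .
\end{equation}

The cusp is regular, and $(\varphi|R)(z)=(-1)^{k+1}\varphi(i-z)$. The points of tangency on the real line are the rationals, with $\theta_p=0$ and $\kappa_p=\operatorname{den}(p)^2$. Modulo $1$ they contribute $\xi=\zeta(2t-1)/\zeta(2t)$, and so do those on $y=1$. Each $p$ modulo $1$ comes from two double cosets, and the packing is symmetric in $x=0$. Hence, writing $A=A(n,t)$,
\begin{equation}\label{eq:ZA}
Z(n,t)=2(A+\xi).
\end{equation}

\subsection{Eichler integrals for the modular group}
Define
$$
g_t(z)=z^{2t-1}-\sum_{p\in\Q/\Z}\operatorname{den}(p)^{-2t}\,\pi\cot\pi(z-p).
$$
This function is odd. For $y>0$ it equals
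$$
z^{2t-1}+\frac{2\pi i}{\zeta(2t)}\Big(\tfrac12\zeta(2t-1)+\sum_{m\ge1}\sigma_{1-2t}(m)e^{2\pi imz}\Big).
$$
Ramanujan's formula for $\zeta(2t-1)$, proved in \cite{Gr}, therefore says that on both half-planes
\begin{equation}\label{eq:ram}
z^{2t-2}g_t(-1/z)-g_t(z)=\sum_{j=1}^{t-1}b_jz^{2j-1},\qquad b_j=\binom{2t}{2j}\frac{B_{2j}B_{2t-2j}}{B_{2t}} .
\end{equation}

Let $f$ be an eigenform of weight $2m$ with $t\le m\le n$. We have $L^*(f,1)\ne0$, by the functional equation and the Euler product. For $z\in D$ put
$$
\tilde f(z)=L^*(f,1)^{-1}\int_{-z}^{i\infty}f(\tau)(\tau+z)^{2m-2}\,d\tau .
$$
This function is negligible, and its $(2m-1)$-st derivative is a nonzero multiple of $f(-z)$. Its period under $S$, in weight $2-2m$, is
\begin{equation}\label{eq:per}
-L^*(f,1)^{-1}\int_0^{i\infty}f(\tau)(\tau+z)^{2m-2}\,d\tau\ \in\ K_{n,t}(i)[z].
\end{equation}

The Maass--Shimura operator $\delta_u=\partial+u/Y$ raises the weight from $(u,0)$ to $(u+2,0)$ under $\PSL_2(\R)$. Its $j$-fold iterate is $\delta_u^j=Y^{1-u-j}\partial^jY^{u+j-1}$. Put $\mathcal D_m=Y^l\delta_{2-2m}^{m-t}$. This operator intertwines the weights $(2-2m,0)$ and $(-k,-l)$.

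The formula for the iterate gives $\partial^{k+1}Y^l=Y^l\delta_{2-2t}^{k+1}$ and $\delta_{2-2m}^{2m-1}=\partial^{2m-1}$. So for holomorphic $\varphi$,
\begin{equation}\label{eq:Dm}
\db^{l+1}\mathcal D_m\varphi=0,\qquad \partial^{k+1}\mathcal D_m\varphi=Y^l\,\delta_{2m}^{n-m}\varphi^{(2m-1)} .
\end{equation}
In particular, $\mathcal D_m$ maps the polynomials in $z$ of degree at most $2m-2$ into $V$, by a map defined over $\Q$.

\begin{lemma}\label{lem:structure}
The Eichler integrals on $D$ are the functions
$$
\alpha\,Y^lg_t+\sum_fx_f\,\mathcal D_m\tilde f+v\qquad(\alpha,x_f\in\C,\ v\in V),
$$
where $f$ runs over the normalized eigenforms of weights $2m$ with $t\le m\le n$.
\end{lemma}

\begin{proof}
Given (a) of Def.\,\ref{def:period}, it is enough to check (b) for $\tau=1$, since $V\oplus\C z^{k+1}$ is stable under $R$. So these functions are Eichler integrals, by \eqref{eq:ram}, \eqref{eq:per} and \eqref{eq:Dm}.

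Conversely, let $\varphi$ be an Eichler integral. After subtracting a multiple of $Y^lg_t$, we may assume that $\psi=Y^{-l}\partial^{k+1}\varphi$ is negligible. It is invariant of weight $(2n,0)$, and it is a polynomial in $1/Y$ of degree $j\le l$ with holomorphic coefficients.

We use Shimura's induction \cite{Sh}. The top coefficient $\psi_j$ is a nonzero multiple of $(Y^2\db)^j\psi$, hence a cusp form on $D$ of weight $2n-2j\ge2t$. The top coefficient of $\delta^j_{2n-2j}\psi_j$ is a nonzero multiple of $\psi_j$, so we can subtract and lower $j$. By \eqref{eq:Dm} we obtain constants $x_f$ such that $\varphi-\sum x_f\mathcal D_m\tilde f$ is killed by $\partial^{k+1}$. This difference lies in $V$.
\end{proof}

\subsection{Proof of Thm.\,\ref{thm:apollo}(i)}
A system with $\alpha=1$ amounts to a cocycle $r$ and a function $\varphi=Y^lg_t+\sum x_f\mathcal D_m\tilde f+v$ on $D$ such that $\varphi|\gamma-\varphi=r_\gamma$ for $\gamma=S,T$. By \eqref{eq:ram} and \eqref{eq:per}, these are linear equations in $(r,x_f,v)$ over $K_{n,t}(i)$. They have a complex solution by Prop.\,\ref{prop:eis}. So they have a solution over $K_{n,t}(i)$, which we fix.

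Put $P_0=Y^lz^{2t-1}+v$. Then $P^-=P_0-\pi i\xi Y^l$ and $P^+=P^-|R-r_R$. Since $Y^l|R=-(Y-2i)^l$,
$$
P^+-P^-=(P_0|R-P_0-r_R)+\pi i\xi\big((Y-2i)^l+Y^l\big).
$$
Hence $\beta\in(-1)^{k+1}\pi\xi+K_{n,t}(i)$. On the other hand, Cor.\,\ref{cor:graph} and \eqref{eq:ZA} give $\beta=(-1)^{k+1}\pi(A+\xi)$. Thus $\pi A\in K_{n,t}(i)\cap\R=K_{n,t}$. \hfill$\Box$

\subsection{Proof of Thm.\,\ref{thm:apollo}(ii)}
By \eqref{eq:cot}, after adding an element of $V$ the Eisenstein system is
$$
F=Y^lz^{2t-1}-\sum_{p\bmod1}w_p\,(Y-Y(p))^l\,\pi\cot\pi(z-p).
$$
The sum is invariant under $R$, so $r_R=-(Y-2i)^l(i-z)^{2t-1}-Y^lz^{2t-1}$.

The real points $p$ account for $Y^lg_t$, and the $w_p$ of the other points add up to $A$. Letting $y\to-\infty$ and using Lem.\,\ref{lem:structure}, we get on $D$
\begin{equation}\label{eq:F}
F=Y^lg_t-\pi iA\,Y^l+M(Y)+\sum_fx_f\mathcal D_m\tilde f ,
\end{equation}
where $M$ is a polynomial of degree less than $l$. Together with \eqref{eq:ram} and \eqref{eq:per}, this determines $r_S$.

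The involutions $R$ and $S$ generate a group of order $6$, in which $W=RS$ has order $3$. Therefore
$$
(r_S-r_R)|(1+W+W^2)=(F|S-F|R)|(1+W+W^2)=0 .
$$
Restrict this to the imaginary axis, on which $W$ sends $ix$ to $i(1-1/x)$. Define $\psi(x)$ by $(r_R-r_S)(ix)=(2i)^li^{2t-1}\psi(x)$. Then
\begin{equation}\label{eq:three}
\psi(x)+x^{2n-2}\psi\Big(1-\frac1x\Big)+(x-1)^{2n-2}\psi\Big(\frac1{1-x}\Big)=0,
\end{equation}
and
\begin{multline*}
\psi(x)=\pi A\big(x^k+(-1)^tx^l\big)-x^{k+1}-(-1)^t(1-x)^{k+1}\\
-\sum_{j=1}^{t-1}(-1)^{t-j}b_jx^{l+2j-1}+\varepsilon(x).
\end{multline*}
Here $\varepsilon$ is the contribution of $M$ and of the cusp forms.

An $R$-invariant summand of $M$ contributes nothing to \eqref{eq:three} and may be discarded. If $l=1$ the constants are $R$-invariant, and if $l=2$ then $Y-i$ is. There are no cusp forms of weight less than $12$. So we may take $\varepsilon=0$ for $(n,t)=(2,2),(4,3),(4,4)$, and $\varepsilon=\eta(1+x^6)$ for $(4,2)$, with an unknown constant $\eta$. Evaluating \eqref{eq:three} gives:
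$$
\begin{array}{c|c|l}
(n,t)&(b_j)&\text{equations}\\ \hline
(2,2)&-5&x=1:\quad 4\pi A=10\\
(4,4)&-\frac{10}3,\,-\frac73,\,-\frac{10}3&x=1:\quad 4\pi A=\frac{40}3\\
(4,3)&-\frac72,\,-\frac72&x=-2:\quad 120\pi A=420\\
(4,2)&-5&x=1:\quad 2\pi A+4\eta=7\\
&&x=-1:\quad 42\pi A+132\eta=141
\end{array}
$$
These yield the first four values.

For $(6,6)$ we have $-691\,(b_j)=(2275,\frac{3003}2,1430,\frac{3003}2,2275)$. Manin's relations for $\Delta$ \cite{Ma} are
\begin{align*}
L^*(\Delta,1):L^*(\Delta,3):L^*(\Delta,5)&=1:\tfrac{691}{1620}:\tfrac{691}{2520},\\
L^*(\Delta,2):L^*(\Delta,4):L^*(\Delta,6)&=1:\tfrac{25}{48}:\tfrac5{12}.
\end{align*}
With \eqref{eq:per} and the functional equation, they show that
$$
\varepsilon=\eta\big(36(1+x^{10})+691x^2(1+x^2)^3+90\vartheta\,(4x+25x^3+42x^5+25x^7+4x^9)\big)
$$
for some $\eta$. At $x=1$ and $x=-1$, equation \eqref{eq:three} reads
\begin{align*}
4\pi A+(5672+9000\vartheta)\,\eta&=11960/691,\\
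2052\pi A+(770400+1215000\vartheta)\,\eta&=4848480/691 .
\end{align*}
Eliminating $A$ gives $691(29713+47250\vartheta)\,\eta=17875$. Subtracting $135$ times the first equation from the second gives $1512\pi A=4680(1-\eta)$. This is the stated formula. \hfill$\Box$

\subsection{Proof of Thm.\,\ref{thm:apollo}(iii)}
For $n\le4$ there are no cusp forms in \eqref{eq:F}, so $\partial^{k+1}(F-Y^lg_t)=0$ on $D$. Differentiating the cotangent series, we obtain
$$
\sum_{\operatorname{Im}p>0}w_p\,\frac{(\bar z-\bar p)^l}{(z-p)^{k+2}}=0\qquad(z\in D),
$$
where $p$ runs over all points of tangency of the strip packing above the real line.

Any bounded Apollonian packing is the preimage of the strip packing under some $h\in\PSL_2(\C)$ with $z_0=h\infty\in D$. Its outer circle corresponds to the real line. If $c_h$ is the lower left entry of $h$, then that of $gh$ is $c_h\,c\,(z_0-p)$. By \eqref{eq:geom}, applied to $gh$, the required sum is $w(c_h)$ times the displayed sum at $z_0$. \hfill$\Box$

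\subsection{A final comment}
The formulas can be checked directly. The points on the real line, together with the nineteen interior points of the square with $\kappa_p\le16$, give the partial sums $1.06105$ for $A(4,4)$ and $0.98481$ for $A(6,6)$. Thm.\,\ref{thm:apollo} gives $1.06103$ and $0.98481$, using $\vartheta\approx0.62221$. The last formula can also be solved for $\vartheta$, so the gasket determines the ratio of the even and odd periods of $\Delta$.

Two things lie outside our results. For lattices we have not treated $t=2$, where the series no longer converges absolutely. And the untwisted series, with $n=0$, has no critical points, so nothing is proved here about sums of powers of the curvatures alone.

\end{document}
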